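\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setenumerate{label=(\roman*)}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Int}{int}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Handles and nonnegative Ricci curvature]{A handle decomposition theorem for manifolds with nonnegative Ricci curvature and superquadratic volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the properness of the Busemann function from Shen's theorem on open manifolds of positive Ricci curvature, provided the order of volume growth exceeds two. We show that a complete $n$-manifold with $\operatorname{Ric}\geq 0$ and $\operatorname{Vol}(B_r)\geq cr^k$, $k>2$, is semistable at infinity. If $n\geq 5$, or if $n=4$ and $k>8/3$, it has a handle decomposition with all indices at most $n-2$.
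\end{abstract}
\maketitle

\section{Introduction}

By the theorem of Gromoll-Meyer \cite{GM69}, a complete noncompact manifold of positive sectional curvature is diffeomorphic to Euclidean space. In dimension three, Schoen-Yau \cite{SY82} reached the same conclusion from $\Ric>0$, and Liu \cite{Liu13} classified the case $\Ric\geq0$. The counterpart in higher dimensions is due to Shen \cite{She93}, building on Wu \cite{Wu87}. If $M^n$ is complete and noncompact with $\Ric>0$, \emph{and its Busemann function is proper}, then $M$ has a proper Morse function whose indices are at most $n-2$. Thus $M$ is homotopy equivalent to a complex of dimension at most $n-2$. Properness is known at the two extremes of volume growth, Euclidean \cite{She96} and linear \cite{Sor98}.

Recently, Pan-Wei \cite{PW22} showed that properness can fail in every dimension $n\geq4$, and there is now an example on $\mathbb R^3$ as well \cite{Ex26}. This leaves the problem of whether the conclusion of Shen's theorem survives. As far as we know, only weaker statements have been obtained without properness. Apart from line bundles over closed manifolds, loops can be pushed to infinity (Sormani \cite{Sor01}), and the homology in degree $n-1$ vanishes (Shen-Sormani \cite{SS01}). See \cite{MP26} for a spectral version and \cite{CMS26} for other recent restrictions. The vanishing theorem makes $H_{n-2}(M;\mathbb Z)$ torsion free, but it allows groups such as $\mathbb Z[1/2]$, which no complex of dimension $n-2$ can have. In this paper we solve the problem for $n\geq5$ when the order of volume growth is larger than two.

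Let $(M,g)$ be a complete connected noncompact manifold. Fix $p\in M$, and let $V(r)$ be the volume of the ball of radius $r$ about $p$. A \textit{Morse exhaustion} is a proper Morse function that is bounded below. It determines a locally finite handle decomposition of $M$. A manifold with one end is \textit{semistable at infinity} if any two proper maps $[0,\infty)\to M$ are properly homotopic. Equivalently, the fundamental groups of the neighborhoods of infinity, based along a ray, satisfy the Mittag-Leffler condition \cite[Section 16.1]{Geo08}. The Whitehead manifold and the complement of the dyadic solenoid are the standard examples for which this fails. Our main result reads as follows.

\begin{theorem}\label{main}
Let $(M,g)$ be a complete $n$-dimensional Riemannian manifold with $\Ric\geq0$. Assume that there are $c>0$ and $k>2$ such that
\begin{equation}\label{growth}
V(r)\geq c\,r^k\quad\text{for all } r\geq1.
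\end{equation}
Then the following hold.
\begin{itemize}
\item[1.] $M$ is semistable at infinity.
\item[2.] If $n\geq5$, or if $n=4$ and $k>8/3$, then $M$ has a Morse exhaustion all of whose critical points have index at most $n-2$.
\end{itemize}
\end{theorem}

The Ricci curvature need not be positive anywhere, and we assume no other curvature bound and no noncollapsing. Dimension three is already covered by \cite{Liu13}. We make three comments on the statement.

(1) The bound $n-2$ is optimal. The product of the Eguchi-Hanson space with a flat torus $\mathbb T^{n-4}$ is Ricci flat, satisfies \eqref{growth} with $k=4$, and has $H_{n-2}\cong\mathbb Z$.

(2) Condition \eqref{growth} does not make the Busemann function proper. The examples of Pan-Wei are universal covers of doubly warped products with a sphere factor. Their growth order can be made arbitrarily large by raising the dimension of the sphere.

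(3) The theorem does not settle the problem for all manifolds with $\Ric\geq0$. Our proof says nothing when \eqref{growth} fails for every $k>2$. In dimension four it gives only item 1 when $2<k\leq8/3$.

The proof has two ingredients. The first is taken from Hong-Wang \cite{HW26}, who study curves minimizing $\int u^\alpha ds$ in order to prove a spectral splitting theorem for manifolds with boundary. The second variation of this functional contains a positive multiple of $|\nabla\log u|^2$, and they play this term against a minimizer produced by an interior end. For them $u$ is supplied by the curvature assumption. We have $\Ric\geq0$ pointwise, so we are free to choose $u$, and we take the Green function. The gradient term then acts like positive Ricci curvature of size $r^{-2}$ at many scales. Weighted geodesics of this kind go back to Fischer-Colbrie \cite{FC85} and Shen-Ye \cite{ShY96}. We use the Bakry-\'Emery form of the computation given by Catino-Mari-Mastrolia-Roncoroni \cite{CMMR24}.

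The second ingredient is a flux estimate. If semistability fails, the complement of some compact set $K$ has nontrivial covers with an interior end. We compare the weighted distances $f_1$ and $f_2$ to the lifts of a far point that lie, respectively, in this end and outside it. The gradients of $f_1+f_2$ and $f_1-f_2$ are orthogonal. Hence the integral of $-\Delta(f_1+f_2)$ near the bisector $\{f_1=f_2\}$ is bounded in terms of $K$ alone. On the other hand, a suitable scale $r$ contributes at least a constant times $V(r)/r^2$ to this integral. This explains the exponent two.

\vskip.1cm
We record two consequences. The first is the homotopy statement of Shen's theorem.

\begin{corollary}\label{cor1}
Under the assumptions of item 2 of Theorem \ref{main}, $M$ is homotopy equivalent to a CW complex of dimension at most $n-2$. In particular, $H_{n-2}(M;\mathbb Z)$ is free abelian.
\end{corollary}

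The second concerns smooth structures. Taylor \cite{Tay97} proved that there are uncountably many smoothings of $\mathbb R^4$ for which every handle decomposition has infinitely many $3$-handles.

\begin{corollary}\label{cor2}
None of these smoothings of $\mathbb R^4$ carries a complete metric with $\Ric\geq0$ that satisfies \eqref{growth} for some $k>8/3$.
\end{corollary}

Section \ref{s2} contains the estimates for the weighted length. In Section \ref{s3} we prove the flux estimate and use it to push loops to infinity. In Section \ref{s4} we construct a Morse exhaustion directly when $k>3-\frac1{n-1}$, which is what we need in dimension four. Section \ref{s5} completes the proofs of the theorem and its corollaries.

\section{Length weighted by the Green function}\label{s2}

From now on $(M,g)$ satisfies the assumptions of Theorem \ref{main}. Then $n\geq3$, and $M$ has one end by the splitting theorem \cite{CG71}. Write $r=d_g(p,\cdot)$, and write $a\asymp b$ if $a/b$ lies between two positive constants. By Li-Yau \cite{LY86}, $M$ has a minimal positive Green function $G$ with pole $p$, and
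\[
G\asymp\Gamma(r),\qquad\text{where }\ \Gamma(r)=\int_r^\infty\frac{s\,ds}{V(s)}.
\]
The Bishop-Gromov inequality gives $\Gamma(\lambda r)\geq\lambda^{2-n}\Gamma(r)$ for $\lambda\geq1$. Compose $G$ with a smooth concave nondecreasing function that is the identity near $0$ and is eventually constant. This gives a smooth positive function $u$ with
\begin{equation}\label{u}
\Delta_g u\leq0,\qquad u\asymp\Gamma(1+r)\leq C(1+r)^{2-k}.
\end{equation}
For $\alpha>0$ set
\[
\phi=\alpha\log u,\qquad \tilde g=e^{2\phi}g,\qquad \mu=e^{2\phi}\Vol_g=e^{-(n-2)\phi}\Vol_{\tilde g}.
\]
The $\tilde g$-length of a curve is $\int u^\alpha ds$. \emph{Unless $g$ is mentioned, lengths, geodesics, gradients and the distance $d$ refer to $\tilde g$.} We put $\rho=d(p,\cdot)$ and $B_t=\{\rho<t\}$. The Laplacian of $(\tilde g,\mu)$ is
\[
\Delta_\mu=\Delta_{\tilde g}-(n-2)\langle\nabla\phi,\nabla\,\cdot\,\rangle=e^{-2\phi}\Delta_g.
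\]
An \emph{upper barrier} for $f$ at $x$ is a smooth function near $x$ that is at least $f$ and equals $f$ at $x$. Lower barriers are defined in the same way.

\subsection{The second variation}
We use the traced second variation in its Riccati form; compare \cite[Section 2]{HW26}.

\begin{lemma}\label{riccati}
Let $f$ be a smooth function on an open set with $|\nabla f|=1$, and let $h=\Delta_\mu f$. Then, along the integral curves of $\nabla f$,
\begin{equation}\label{ric}
h'\leq-\frac{(h+(n-2)\phi')^2}{n-1}-\Big(\frac1\alpha-n+2\Big)\phi'^2.
\end{equation}
\end{lemma}

\begin{proof}
The formulas for a conformal change give
\[
\Ric_{\tilde g}+(n-2)\nabla^2_{\tilde g}\phi=\Ric_g-(\Delta_g\phi)\,g-(n-2)\,d\phi\otimes d\phi.
\]
By \eqref{u} we have $-\Delta_g\phi\geq\alpha^{-1}|d\phi|_g^2$. So the right side is at least $(\alpha^{-1}-n+2)\,d\phi\otimes d\phi$. Now apply the weighted Bochner formula to $f$, and use $|\nabla^2f|^2\geq(\Delta_{\tilde g}f)^2/(n-1)$.
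\end{proof}

In the rest of this section and in Section \ref{s3} we fix
\[
\alpha=\frac1{2n},\qquad N=2n-2.
\]
Since $\frac{(h+y)^2}{n-1}+\frac{y^2}{n-2}\geq\frac{h^2}{2n-3}$ for all $y$, inequality \eqref{ric} implies
\begin{equation}\label{ricN}
h'\leq-\frac{h^2}{N-1}-4\phi'^2.
\end{equation}
Let $f=\tau$ be the distance from a point, before the cut locus. Then $(\tau^2h)'\leq N-1-4\tau^2\phi'^2$, and therefore
\begin{equation}\label{lap}
h(L)\leq\frac{N-1}{L}-\frac4{L^2}\int_0^L\tau^2\phi'^2\,d\tau.
\end{equation}
In particular, the Laplacian comparison and the Bishop-Gromov inequality hold for $(\tilde g,\mu)$ with dimension $N$.

We also need the Poincar\'e inequality on covers of open subsets of $M$. Let $B$ be a ball of radius $s$ in such a cover, and suppose that the concentric ball $4B$ is relatively compact. If $v$ is Lipschitz with mean $\bar v$ on $B$, then
\begin{equation}\label{poincare}
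\int_B|v-\bar v|\,d\mu\leq2^{N+1}s\int_{2B}|\nabla v|\,d\mu.
\end{equation}
This follows from the segment argument of Cheeger-Colding \cite{CC96}, which is local. Indeed, points $y_1,y_2\in B$ are joined by a minimizing geodesic $\gamma_{y_1y_2}:[0,1]\to2B$. For $\tau\geq\frac12$, the map $y_2\mapsto\gamma_{y_1y_2}(\tau)$ is injective off the cut locus, and its $\mu$-Jacobian is at least $2^{-N}$ by \eqref{lap}. Integrate $|v(y_1)-v(y_2)|\leq2s\int_0^1|\nabla v|(\gamma_{y_1y_2})\,d\tau$ over $B\times B$, and use the symmetry in $y_1,y_2$.

\subsection{Steep scales}
The last term in \eqref{lap} is useful at the scales where $\phi$ drops by a definite amount.

\begin{definition}
Given $\Lambda\geq2$, a number $t\geq16N(\Lambda+2)$ is \textit{steep} if $\phi(x)-\phi(y)\geq1$ whenever $\rho(x)\leq t$ and $\rho(y)\geq\Lambda t$.
\end{definition}

\begin{lemma}\label{scales}
The metric $\tilde g$ is complete, and $\mu(B_t)/t^2\to\infty$ as $t\to\infty$. Moreover, $\Lambda$ can be chosen with the following property. For every $A>1$ there is $A'$ such that, for arbitrarily large steep $t$, the interval $[At,A't]$ contains a steep number.
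\end{lemma}

\begin{proof}
Let $w(r)=\Gamma(1+r)^\alpha$ and $F(r)=\int_0^rw$. The function $w$ is decreasing, and $w(\lambda r)\geq\lambda^{-1/2}w(r)$ for $\lambda\geq1$. Hence
\[
rw(r)\leq F(r)\leq2rw(r),\qquad F(\lambda r)\geq\lambda^{1/2}F(r).
\]
We have $e^\phi\asymp w(r)$ by \eqref{u}, and so $\rho\asymp F(r)$. Thus $\rho$ is proper and $\tilde g$ is complete. The ball $B_t$ contains the $g$-ball about $p$ of some radius $r$ with $F(r)\asymp t$. Therefore
\[
\frac{\mu(B_t)}{t^2}\geq c'\,\frac{w(r)^2V(r)}{r^2w(r)^2}=c'\,\frac{V(r)}{r^2}\to\infty.
\]

Put $\bar\phi(t)=\log w(F^{-1}(t))$. The inequalities above, together with \eqref{u} and $F(r)\leq w(0)r$, give constants $C_0,\varepsilon_0>0$ such that
\[
0\leq\bar\phi(t)-\bar\phi(\lambda t)\leq\log\lambda,\qquad|\phi-\bar\phi(\rho)|\leq C_0,\qquad\bar\phi(t)\leq C_0-\varepsilon_0\log t.
\]
Choose $\Lambda\geq2$ with $\varepsilon_0\log\Lambda\geq2(2C_0+1)$. The numbers $\bar\phi(\Lambda^j)-\bar\phi(\Lambda^{j+1})$ are bounded, and the lower limit of their averages is at least $2(2C_0+1)$. So they are at least $2C_0+1$ for a set of indices of positive lower density.

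Thus the indices $j_1<j_2<\cdots$ for which $\Lambda^j$ is steep satisfy $j_i\leq C_1i$ for some $C_1$. Choose $m$ with $\Lambda^m\geq A$. Then $m\leq j_{i+m}-j_i\leq2C_1m$ for infinitely many $i$, and we take $A'=\Lambda^{2C_1m}$.
\end{proof}

We fix this $\Lambda$ and set $\Lambda_1=2N(\Lambda+2)+1$.

\subsection{Almost minimizing curves}
Call a curve in $M$ \textit{almost minimizing} if its length exceeds the distance between its endpoints by at most $2$. Subarcs inherit this property. On a cover of an open subset of $M$, we keep the symbols $\tilde g,\mu,\phi,\rho$ for the pullbacks.

\begin{lemma}\label{focus}
Let $t$ be steep. Let $\sigma$ be a minimizing geodesic from $x$ to $y$ in a cover of an open subset of $M$, and assume that its projection is almost minimizing. If $\rho(x)\leq t$ and $\rho(y)\geq\Lambda_1t$, then the distance to $y$ has an upper barrier $f$ at $x$ with
\[
\Delta_\mu f(x)\leq-\frac1{2(\Lambda+2)t}.
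\]
\end{lemma}

\begin{proof}
Parametrize $\sigma$ by arclength on $[0,L]$, and let $T=(\Lambda+2)t$. Then $L\geq2NT$ and $\rho(\sigma(T))\geq T-2-t\geq\Lambda t$. So $\phi$ changes by at least $1$ along $\sigma|_{[0,T]}$, and $\int_0^T\phi'^2\geq1/T$.

For small $\varepsilon>0$, the point $\sigma(L-\varepsilon)$ has no conjugate point on $\sigma|_{[0,L-\varepsilon]}$. Let $f$ be $\varepsilon$ plus the length of the nearby geodesics issuing from that point. This is an upper barrier at $x$, and \eqref{lap} gives
\[
\Delta_\mu f(x)\leq\frac{N-1}{L-\varepsilon}-\frac1T\leq-\frac1{2T}.\qedhere
\]
\end{proof}

As a consequence, long curves that are almost minimizing stay away from $p$. The proof applies the maximum principle to the excess function of Abresch-Gromoll \cite{AG90}, here to bound it from below.

\begin{proposition}\label{avoid}
If $t$ is steep, then every almost minimizing curve with both endpoints in $\{\rho\geq\Lambda_1t\}$ is disjoint from $\overline B_{t/2}$.
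\end{proposition}

\begin{proof}
Let $x,y$ be the endpoints, let $e=d(x,\cdot)+d(\cdot,y)-d(x,y)\geq0$, and let $T=(\Lambda+2)t$. In the barrier sense on $B_t$, we have $\Delta_\mu e\leq-1/T$ by Lemma \ref{focus}, and $\Delta_\mu\rho^2\leq2N$. Hence $e+\rho^2/(4NT)$ takes its minimum over $\overline B_t$ on the boundary. On $\overline B_{t/2}$ this gives $e\geq3t^2/(16NT)\geq3$. But $e\leq2$ along the curve.
\end{proof}

\section{Pushing loops to infinity}\label{s3}

Let $E_R$ be the unbounded component of $M\setminus\overline B_R$. This section is devoted to the following statement.

\begin{theorem}\label{push}
\begin{enumerate}
\item For every $R>0$, the map $\pi_1(E_R)\to\pi_1(M)$ is onto.
\item For every compact $K\subset M$ there is $R_1$ with the following property. For all $R\geq R_1$ and $q\in E_R$, the groups $\pi_1(E_{R_1},q)$ and $\pi_1(E_R,q)$ have the same image in $\pi_1(M\setminus K,q)$.
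\end{enumerate}
\end{theorem}

Part (i) is essentially Sormani's theorem \cite{Sor01}, and it will come out along the way. The new point is (ii), where the homotopies must avoid $K$ and $R_1$ must not depend on $R$.

Fix $K$, and let $E$ be the unbounded component of $M\setminus K$. Choose a steep $t_0$ with $K\subset B_{t_0/2-1}$, and put $R_0=\Lambda_1t_0$. Given $R\geq R_0$, choose steep numbers $t_1\geq2R$ and $t_2\geq\Lambda_1t_1$. Since $E_R$ is connected, it suffices to treat one base point $q\in E_R$. We take one with $\rho(q)\geq\Lambda_1t_2$.

Let $H\subset\pi_1(E,q)$ be the image of $\pi_1(E_R,q)$, and let $\pi:(\hat E,\hat q)\to(E,q)$ be the corresponding cover. The component of $\pi^{-1}(E_R)$ containing $\hat q$ is mapped bijectively onto $E_R$. It plays the role of the interior end in \cite{HW26}. If the cover is trivial there is nothing to prove, so assume that it is not. Using the length metric $\hat d$ of $\hat E$, define
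\[
f_1=\hat d(\cdot,\hat q),\qquad f_2=\hat d\big(\cdot,\pi^{-1}(q)\setminus\{\hat q\}\big),
\]
and set
\[
O=\{\rho>R_0,\ |f_1-f_2|<2\},\qquad Z=\{\rho\geq R_0+\tfrac12,\ |f_1-f_2|\leq1\}.
\]

\begin{lemma}\label{bisector}
At every $x\in O$ we have $\min\{f_1,f_2\}=d(\pi x,q)$, and each $f_i(x)$ is realized by a geodesic $\sigma_i$ whose projection is almost minimizing. The set $Z$ is compact. In the barrier sense on $O$,
\[
\Delta_\mu(f_1+f_2)\leq-\frac1{(\Lambda+2)t_2}.
\]
\end{lemma}

\begin{proof}
By Proposition \ref{avoid}, almost minimizing curves from $\pi x$ to $q$ stay in $E\setminus B_{t_0/2}$, which is closed in $M$. Lifting a minimizing geodesic gives the formula for $\min\{f_1,f_2\}$. So both $f_i(x)$ are less than $d(\pi x,q)+2$, and a minimizing sequence for $f_i(x)$ eventually projects into $E\setminus B_{t_0/2}$. A subsequence of the projections converges uniformly, and the lift of the limit is $\sigma_i$.

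Suppose that $\rho(x)\geq\Lambda_1t_1$. Then both projections miss $\overline B_R$, by Proposition \ref{avoid}. So $\hat q$ is joined to another lift of $q$ inside $\pi^{-1}(E_R)$, which is impossible. Hence $\rho<\Lambda_1t_1\leq t_2$ on $O$, and Lemma \ref{focus} gives the Laplacian bound.

Finally, $Z$ is closed. Each of its points is the endpoint of a geodesic of bounded length from $\hat q$ whose projection stays in $E\setminus B_{t_0/2}$. The initial vectors of such geodesics form a compact set, so $Z$ is compact.
\end{proof}

\begin{lemma}\label{long}
Every loop in $E$ at $q$ whose class is not in $H$ has length at least $2\rho(q)-2R_0$. Equivalently,
\begin{equation}\label{star}
f_1+f_2\geq2\rho(q)-2R_0\quad\text{on }\hat E.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell=\inf(f_1+f_2)$, which is the infimum of the lengths of these loops. Suppose that $\ell<2\rho(q)-2R_0$. Then a minimizing sequence eventually stays in $\{\rho\geq R_0+\varepsilon\}$ for some $\varepsilon>0$, so the infimum is attained. At the midpoint of the lifted minimizer we have $f_1=f_2=\ell/2$. Thus $f_1+f_2$ has a minimum at a point of $O$, contrary to Lemma \ref{bisector}.
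\end{proof}

An upper bound for the Laplacian in the barrier sense also holds in the sense of distributions. Hence
\[
\nu=-\big(\Delta_\mu(f_1+f_2)\big)\mu
\]
is a Radon measure on $O$, bounded below by a positive multiple of $\mu$. Put
\[
\eta=\big(1-|f_1-f_2|\big)_+.
\]
Since $|\nabla f_1|=|\nabla f_2|=1$ almost everywhere, we have $\langle\nabla(f_1-f_2),\nabla(f_1+f_2)\rangle=0$. It follows that $\langle\nabla\eta,\nabla(f_1+f_2)\rangle=0$ almost everywhere. Let $\zeta$ be locally Lipschitz near the support of $\eta$, and zero on $\{\rho\leq R_0+\frac12\}$. Then $\zeta\eta$ is a Lipschitz function supported in $Z$, and
\begin{equation}\label{flux}
\int\zeta\eta\,d\nu=\int\eta\,\langle\nabla\zeta,\nabla(f_1+f_2)\rangle\,d\mu.
\end{equation}
We first use this identity to get an upper bound.

\begin{lemma}\label{upper}
There is a constant $C_K$, independent of $R$ and $q$, such that
\[
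\int_{\{\rho\geq R_0+1\}}\eta\,d\nu\leq C_K.
\]
\end{lemma}

\begin{proof}
In \eqref{flux}, let $\zeta$ increase linearly in $\rho$ from $0$ to $1$ on $[R_0+\frac12,R_0+1]$. The right side is at most $4\mu(Z\cap\{\rho\leq R_0+1\})$. So it is enough to bound the number of points of $Z$ over a given $\bar x\in\overline B_{R_0+1}$.

Let $x\neq x'$ be two such points. Let $\sigma,\sigma'$ be the projections of geodesics that realize $f_1(x)$ and $f_1(x')$. They run from $\bar x$ to $q$, miss $\overline B_{t_0/2}$, and have length at most $\rho(q)+R_0+2$. Since $x\neq x'$, the class of the loop $\sigma^{-1}*\sigma'$ is not in $H$.

Put $T_0=2R_0+3$. By compactness there is $\theta_0>0$, depending only on $(M,\tilde g)$ and $R_0$, with the following property. If a unit vector at a point of $\overline B_{R_0+1}$ is rotated through an angle less than $\theta_0$, then each point of its geodesic, up to time $T_0$, traces a curve of length less than $1$.

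Suppose that $\sigma$ and $\sigma'$ make an angle less than $\theta_0$ at $\bar x$. The resulting family of geodesic segments stays within distance $1$ of $\sigma$, so it misses $K$. Hence $\sigma^{-1}*\sigma'$ is homotopic in $E$ to a loop of length at most
\[
2(\rho(q)+R_0+2-T_0)+1<2\rho(q)-2R_0.
\]
This contradicts Lemma \ref{long}. So the initial directions attached to the points of $Z$ over $\bar x$ are $\theta_0$-separated, and their number is bounded in terms of $n$ and $\theta_0$.
\end{proof}

For the lower bound, apply Lemma \ref{scales} with $A=5\Lambda_1$. Call $t$ \textit{admissible} if $t\geq10(R_0+1)$, $t$ is steep, and there is a steep $t'\in[At,A't]$. There are arbitrarily large admissible numbers.

\begin{lemma}\label{lower}
Let $t$ be admissible, let $R_1=\Lambda_1t$, and assume that $\rho(q)\geq\Lambda_1t'$. If $f_1=f_2$ at some point of $\{\rho>R_1\}$, then
\[
\int_{\{\rho\geq R_0+1\}}\eta\,d\nu\geq c_0\,\frac{\mu(B_t)}{t^2},
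\]
where $c_0>0$ depends only on $N$, $\Lambda$ and $A'$.
\end{lemma}

\begin{proof}
We claim that $Z$ contains a point $x$ with $\rho(x)=R_1$. Otherwise the characteristic function of $\{\rho>R_1\}$ is locally constant near the support of $\eta$. Taking it as $\zeta$ in \eqref{flux} gives $\int_{\{\rho>R_1\}}\eta\,d\nu=0$. This is false, because $\eta>0$ on a nonempty open subset of $\{\rho>R_1\}$.

Let $\sigma_1,\sigma_2$ be the geodesics from $x$ given by Lemma \ref{bisector}, and set $x_i=\sigma_i(3R_1)$. Then
\[
f_1(x_1)=f_1(x)-3R_1\leq\rho(q)-2R_1+1.
\]
Together with \eqref{star}, this gives
\[
(f_2-f_1)(x_1)\geq2\rho(q)-2R_0-2f_1(x_1)\geq4R_1-2R_0-2\geq R_1.
\]
In the same way, $(f_1-f_2)(x_2)\geq R_1$. By Proposition \ref{avoid}, the broken geodesic from $x_1$ through $x$ to $x_2$ lies in $\{t/2\leq\rho\leq4R_1\}$.

Let $s=t/10$, and define
\[
v=\int_{-\infty}^{f_1-f_2}(1-|\tau|)_+\,d\tau.
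\]
Then $|\nabla v|\leq2\eta$ and $|v-\frac12|=\frac12(1-\eta^2)\geq\frac12-\eta$. Moreover, $v=0$ on the ball of radius $s$ about $x_1$, and $v=1$ on the ball of radius $s$ about $x_2$. By continuity, there is a point $y$ on the broken geodesic such that $v$ has mean $\frac12$ on the ball $B\subset\hat E$ of radius $s$ about $y$. The ball $4B$ is relatively compact, and $2B\subset\{R_0+1<\rho<t'\}$. From \eqref{poincare} we get
\[
\tfrac12\mu(B)\leq(1+2^{N+2}s)\int_{2B}\eta\,d\mu.
\]

The ball $B$ projects onto the ball of radius $s$ about $\pi y$ in $M$, and $B_t$ lies within distance $5R_1$ of $\pi y$. The Bishop-Gromov inequality therefore gives $\mu(B)\geq(50\Lambda_1)^{-N}\mu(B_t)$. Finally, Lemma \ref{focus} at the steep scale $t'$ gives
\[
\nu\geq\frac{\mu}{(\Lambda+2)t'}\geq\frac{\mu}{(\Lambda+2)A't}\quad\text{on }O\cap2B.
\]
The lemma follows from these three estimates.
\end{proof}

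We can now prove the theorem of this section.

\begin{proof}[Proof of Theorem \ref{push}]
For (ii), use Lemma \ref{scales} to choose an admissible $t$ with $c_0\mu(B_t)/t^2>C_K$, and let $R_1=\Lambda_1t$. Given $R\geq R_1$, take $q$ as above, with $\rho(q)\geq\Lambda_1t'$ as well. Suppose that a loop in $E_{R_1}$ at $q$ has its class outside $H$. Its lift runs in $\{\rho>R_1\}$ from $\hat q$, where $f_1<f_2$, to another lift of $q$, where $f_2<f_1$. So $f_1=f_2$ somewhere on it. Lemmas \ref{upper} and \ref{lower} now contradict the choice of $t$.

For (i), take $K=\emptyset$. Then $\hat E$ is complete, so the proof of Lemma \ref{bisector} applies on all of $\{|f_1-f_2|<2\}$. If the cover were nontrivial, there would be a shortest loop with class outside $H$. Its midpoint would give the same contradiction as in Lemma \ref{long}.
\end{proof}

\section{The weighted distance to infinity}\label{s4}

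In dimension four, Theorem \ref{push} cannot be turned into a handle decomposition by general position. When the volume grows a little faster, a larger exponent $\alpha$ brings infinity to finite distance. The distance to infinity is then a proper substitute for the Busemann function.

\begin{proposition}\label{direct}
Suppose that $k>3-\frac1{n-1}$ and that $(M,g)$ contains no line. Then $M$ has a Morse exhaustion with all indices at most $n-2$.
\end{proposition}

We use Wu's smoothing theorem \cite{Wu87}, as Shen does in \cite{She93}, in the following form. Suppose that a locally Lipschitz function on a Riemannian manifold has a lower barrier at every point. Assume that the Hessians of the barriers at the contact points are locally uniformly bounded below, and that their traces on all hyperplanes are locally uniformly positive. Then the function is a uniform limit of smooth functions whose Hessians have positive trace on all hyperplanes.

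\begin{proof}
By the assumption on $k$, we may choose $\alpha$ with $\frac1{k-2}<\alpha<\frac{n-1}{n-2}$. We use the notation of Section \ref{s2} with this $\alpha$. Let $D(x)>0$ be the infimum of the $\tilde g$-lengths of divergent curves from $x$. The function $D$ is $1$-Lipschitz.

\vskip.1cm
\textbf{Step 1:} $D\to0$ at infinity.
\vskip.1cm

Take a $g$-ray $\gamma$ from $x$, and let $m=r(\gamma(s_0))$ be the minimum of $r$ on it. Then
\[
r(\gamma(s))\geq\max\{m,|s-s_0|-m\}\geq\tfrac13(m+|s-s_0|).
\]
By \eqref{u}, $D(x)\leq C(1+m)^{1-\alpha(k-2)}$. Moreover, $m\to\infty$ as $x\to\infty$, since otherwise a sequence of these rays would converge to a line.

\vskip.1cm
\textbf{Step 2:} $\Delta_\mu D\leq-c_1/D$ in the barrier sense, for some $c_1>0$.
\vskip.1cm

Take shortest curves from $x$ to $\{r=R\}$, and let $R\to\infty$. Their lengths are at most $D(x)$. So a subsequence converges to an inextendible geodesic $\sigma$ of length at most $D(x)$, and $\sigma$ is necessarily divergent. Hence $\sigma$ is defined on $[0,D(x))$, and $D(\sigma(\tau))=D(x)-\tau$. For $0<\tau<D(x)$, the function
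\[
D_\tau=d(\cdot,\sigma(\tau))+D(x)-\tau
\]
is smooth near $\sigma([0,\tau))$ and is an upper barrier for $D$ at $x$.

Put $\kappa=\frac{2(n-2)}{n-1}\geq1$ and $\varepsilon=\frac1\alpha-\frac{n-2}{n-1}>0$. Following Wylie \cite{Wyl17}, we consider $y=e^{\kappa\phi}\Delta_\mu D_\tau$. Along $\sigma$, traversed towards $x$, inequality \eqref{ric} becomes
\begin{equation}\label{y}
y'\leq-\frac{e^{-\kappa\phi}y^2}{n-1}-\varepsilon e^{\kappa\phi}\phi'^2.
\end{equation}
Since $\phi\to-\infty$ along $\sigma$, there is a time $\tau_0$ at which $e^{\kappa\phi/2}$ has half its value at $x$. For $\tau>\tau_0$, the first term on the right of \eqref{y} gives
\[
y(\sigma(\tau_0))\leq(n-1)\Big(\int_{\tau_0}^\tau e^{-\kappa\phi}\Big)^{-1}.
\]
In terms of $g$-arclength, this integral is $\int e^{(1-\kappa)\phi}ds$. It tends to infinity as $\tau\to D(x)$, because $\phi$ is bounded above and $g$ is complete. The second term and the Cauchy-Schwarz inequality give
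\[
y(x)\leq y(\sigma(\tau_0))-\frac{\varepsilon e^{\kappa\phi(x)}}{\kappa^2D(x)}.
\]
Thus $\Delta_\mu D_\tau(x)\leq-\varepsilon/(2\kappa^2D(x))$ for $\tau$ close to $D(x)$.

\vskip.1cm
\textbf{Step 3:} smoothing.
\vskip.1cm

Let $\beta=-D_\tau$, a lower barrier for $-D$ at $x$. Let $H$ be the $g$-mean curvature of its level set with respect to the $g$-unit normal $\xi$ along which $\beta$ increases. Since $|d\beta|_g=e^\phi$, we have $\Delta_g\beta=e^\phi(H+\partial_\xi\phi)$. Up to a fixed positive factor, this is the mean curvature of the level set in the metric $g'=e^{2\phi/(n-1)}g$.

We work in $g'$ from now on, with constants that are locally uniform in $x$. The Hessian of $\beta$ at $x$ has three properties.
\begin{enumerate}
\item Its trace on $\xi^\perp$ is at least some $c_2>0$, by Step 2.
\item It is bounded below. Indeed, $D_\tau\leq D_{\tau_1}$ with equality at $x$, for any small fixed $\tau_1$.
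\item Its contraction with $\xi$ is bounded, because $|d\beta|_{g'}$ is a fixed smooth positive function.
\end{enumerate}
It follows that its trace on a hyperplane making an angle $\theta$ with $\xi^\perp$ is at least $c_2-C\sin\theta$. Adding $\lambda\,d\beta\otimes d\beta$ increases this trace by $\lambda|d\beta|^2\sin^2\theta$. For large $\lambda$, all these traces are then at least $c_2/2$.

By Step 1, $-D$ is a proper map to $[-\max D,0)$. So we can choose a smooth function $\chi$ on this interval, with $\chi'>0$ and $\chi\to\infty$ at $0$, such that $\chi''/\chi'$ exceeds the required $\lambda$ on each level set. Wu's theorem applies to $\chi(-D)$. It yields a smooth exhaustion whose Hessian has positive trace on all hyperplanes. A small perturbation in the fine $C^2$ topology is a Morse exhaustion with the same property. Its Hessian is not negative definite on any hyperplane, so its indices are at most $n-2$.
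\end{proof}

\section{Proof of the main theorem}\label{s5}

It remains to pass from Theorem \ref{push} to handles when $n\geq5$. We use the handle exchanges of Siebenmann \cite{Sie65} and the following case of Wall's theorem \cite{Wal71}. Let $W$ be a compact connected manifold of dimension at least five, and let $S$ be a boundary component such that $\pi_1(S)\to\pi_1(W)$ is onto. Then $W$ is obtained from a collar of $S$ by attaching handles of index at least two.

By a \textit{neighborhood of infinity} we mean a connected codimension zero submanifold $X\subset M$, closed as a subset, with bounded complement and with connected or empty boundary. There are arbitrarily small ones, since boundary components can be joined by drilling out arcs. We call $X$ \textit{full} if $\pi_1(E_R)\to\pi_1(X)$ is onto for all large $R$.

\begin{lemma}\label{exchange}
Let $n\geq5$.
\begin{enumerate}
\item The complement of any compact set $K$ contains a full neighborhood of infinity.
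\item Let $X$ be full. Then there is a full $X'\subset\Int X$ such that $W=X\setminus\Int X'$ is connected and $\pi_1(\partial X')\to\pi_1(W)$ is onto. Given a compact set $K$, we may take $X'$ disjoint from $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first describe the basic move. Let $S$ be a closed connected hypersurface that divides a connected $n$-manifold into two sides. Let $P$ be a $2$-disc properly embedded in one side, with $\partial P\subset S$. Transfer a thin tubular neighborhood of $P$ to the other side.

The receiving side gains a $2$-handle. The other side loses a neighborhood of a submanifold of codimension at least three. So the new fundamental group of each side is a quotient of the old one, and loops missing the handle keep their meaning. The hypersurface stays connected, and its paths can be moved off $\partial P$ beforehand. Now suppose that the interiors of some disjoint embedded discs meet $S$ transversally in finitely many circles. Applying the move to innermost subdiscs removes these circles one at a time.

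(i) Choose a neighborhood of infinity $Y\subset E_{R_1}$, with $R_1$ given by Theorem \ref{push} for $K$. Apply the theorem again to $M\setminus\Int Y$. It shows that the image $H_Y$ of $\pi_1(E_R)$ in $\pi_1(Y)$ does not depend on $R$ for large $R$, when base points are moved along a ray. Since $Y\setminus E_R$ is compact, $\pi_1(Y)$ is generated by $H_Y$ and finitely many elements $a_i$. By the choice of $R_1$, each $a_i$ agrees in $\pi_1(M\setminus K)$ with some $h_i\in H_Y$.

Represent the elements $a_ih_i^{-1}$ by circles in $\Int Y$. As $n\geq5$, they bound disjoint embedded discs in $M\setminus K$, transverse to $\partial Y$. Use the move to make these discs disjoint from the boundary. The fundamental group of the resulting neighborhood is a quotient of $\pi_1(Y)$ in which $a_i=h_i$. So this neighborhood is full.

(ii) Enlarge $K$ so that it contains $M\setminus\Int X$. By (i), choose a full $Y\subset M\setminus K$, and then a full $X'\subset\Int Y$. The modifications below must be made inside $Y$, so we need a preliminary choice.

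The group $\pi_1(X)$ is the quotient of $\pi_1(X\setminus\Int Y)*\pi_1(Y)$ given by van Kampen's theorem. Take finitely many generators $b_j$ of the first factor. Since $X$ is full, each $b_j$ is homotopic in $X$ to a loop in $Y$. We take $X'$ so small that it misses these homotopies. Put $W=X\setminus\Int X'$ and $W_Y=Y\setminus\Int X'$. Both are connected, because $\partial X'$ is. By our choice, $\pi_1(W_Y)\to\pi_1(W)$ is onto. This property and the fullness of $X'$ are preserved by moves along discs in $\Int Y$.

It is therefore enough to make $\pi_1(\partial X')\to\pi_1(W_Y)$ onto by such moves. The group $\pi_1(W_Y)$ is generated by $\pi_1(\partial X')$ and finitely many disjoint arcs $a_i$ with endpoints on $\partial X'$, closed up in $\partial X'$. Since $Y$ is full, each $a_i$ is homotopic in $Y$, with fixed endpoints, to an arc in $X'$.

Make this homotopy, a map of a disc, transverse to $\partial X'$. The preimage of $\partial X'$ consists of circles and one arc joining the endpoints of $a_i$. Keep only the part of the disc between $a_i$ and this arc. By general position we obtain disjoint embedded discs in $\Int Y$, each bounded by $a_i$ and an arc in $\partial X'$, and lying in $W_Y$ near its boundary. Use the move to remove the interior circles. The discs then lie in the new $W_Y$, so every $a_i$ is homotopic there into the new $\partial X'$. This proves (ii).
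\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{push}(ii) is the Mittag-Leffler condition, so item 1 holds.

Suppose that $n\geq5$. By Theorem \ref{push}(i), $X_0=M$ is full. Lemma \ref{exchange}(ii) gives full neighborhoods $X_0\supset X_1\supset X_2\supset\cdots$ with empty intersection such that, for $W_j=X_j\setminus\Int X_{j+1}$, the map $\pi_1(\partial X_{j+1})\to\pi_1(W_j)$ is onto. By Wall's theorem, $W_j$ is built from $\partial X_{j+1}$ with handles of index at least two. Turning this decomposition upside down, we build $W_j$ from $\partial X_j$ with handles of index at most $n-2$. The corresponding Morse functions $W_j\to[j,j+1]$ fit together to give the required exhaustion.

Suppose that $n=4$ and $k>8/3$. If $M$ contains no line, apply Proposition \ref{direct}. Otherwise $M=\mathbb R\times\Sigma$ by \cite{CG71}, and $\Sigma$ is noncompact by \eqref{growth}. Like every connected open manifold, $\Sigma$ has a Morse exhaustion without local maxima. Its indices are at most two. Adding the square of the $\mathbb R$-coordinate gives a Morse exhaustion of $M$ with the same indices.
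\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
A Morse exhaustion gives a homotopy equivalence with a CW complex that has one $j$-cell for each critical point of index $j$. By Theorem \ref{main}, there are no cells of dimension above $n-2$. So $H_{n-2}(M;\mathbb Z)$ is a subgroup of the free abelian group of cellular $(n-2)$-chains, and hence is free. In dimension four the theorem gives a handle decomposition without $3$-handles, which Taylor's smoothings do not have.
\end{proof}

\end{document}
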